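\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,centering]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\nc}{\newcommand}
\nc{\F}{\mathbb F}\nc{\Q}{\mathbb Q}\nc{\Z}{\mathbb Z}\nc{\Cp}{{\mathbb C_p}}
\nc{\bbP}{\mathbb P}\nc{\bbL}{\mathbb L}
\nc{\calC}{\mathcal C}\nc{\calF}{\mathcal F}\nc{\calM}{\mathcal M}
\nc{\calO}{\mathcal O}\nc{\calY}{\mathcal Y}
\nc{\fraka}{\mathfrak a}\nc{\frakb}{\mathfrak b}\nc{\frakm}{\mathfrak m}\nc{\frakD}{\mathfrak D}
\nc{\Gal}{\mathrm{Gal}}\nc{\GL}{\mathrm{GL}}\nc{\SL}{\mathrm{SL}}\nc{\PGL}{\mathrm{PGL}}
\nc{\Sol}{\mathrm{Sol}}\nc{\et}{\textup{\'et}}

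\begin{document}

\title[Universality of the Lubin--Tate tower mod $p$]{Universality of the mod $p$ cohomology of the Lubin--Tate tower over ramified fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a $p$-adic field with $p\geq 5$, residue cardinality $q$ and ramification index at least $q+2$. We show that every irreducible mod $p$ Galois representation of $F$, of any dimension, occurs in Scholze's functor applied to some irreducible admissible representation of $\GL_2(F)$. We also treat wildly ramified Galois representations. The proof rests on a universality theorem for Hasse--Witt matrices of Drinfeld coverings of Mumford curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$ with ramification index $e$ and residue cardinality $q$. This paper has two goals. The first is to determine which irreducible mod $p$ Galois representations occur in the cohomology of the Lubin--Tate tower for $\GL_2(F)$ when $F$ is sufficiently ramified. It turns out that all of them do. The second, on which the first depends, is to realize prescribed Frobenius modules in the coherent cohomology of the first Drinfeld covering. Throughout the paper, we assume that $q$ is odd and $q\geq 5$. We start with the $\ell$-adic picture, to which our results should be compared.

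\subsection{Monodromy and the dual group}
For $\ell\neq p$, Ansch\"utz--Louren\c co--Wu--Yu \cite{ALWY23} study the nearby cycles of Satake sheaves on $p$-adic local models. They show that these carry filtrations indexed by the weights of the dual group, and deduce for split groups that inertia acts unipotently. The dual group continues to govern the Galois action at deeper level. Indeed, Fargues--Scholze \cite{FS21} attach a semisimple parameter $\varphi_\pi$ to each irreducible smooth $\ell$-adic or mod $\ell$ representation $\pi$. Koshikawa \cite{Kos21} proved that, up to a twist, only constituents of $r_\mu\circ\varphi_\pi$ occur in the $\pi$-part of the cohomology of a local Shimura variety. For $\GL_2(F)$ and the Lubin--Tate tower, these have dimension at most $2$.

One of the main questions in this circle of ideas is how much of it survives for $\ell=p$. The relevant sheaf theory has been developed in \cite{Man22,HM22,ALBM24}. The basic test case is the functor
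\[
S^1(\pi)=H^1_{\et}(\bbP^1_{\Cp},\calF_\pi)
\]
of Scholze \cite{Sch18}. Here $\pi$ is a smooth mod $p$ representation of $\GL_2(F)$, and $\calF_\pi$ is its descent along the Gross--Hopkins period map. If $\pi$ is a non-Eisenstein Hecke eigenspace of quaternionic automorphic forms, then $S^1(\pi)$ recovers the expected two-dimensional Galois representation \cite[Theorem 1.5]{Sch18}. For $F=\Q_p$, Colmez--Dospinescu--Nizio\l\ \cite{CDN23} showed that no absolutely irreducible representation of dimension greater than $2$ embeds in the mod $p$ cohomology of the Drinfeld tower. For $F\neq\Q_p$, pathologies are known on the side of $\GL_2(F)$: there are too many supersingular representations \cite{BP12}, and the Drinfeld tower yields non-admissible ones \cite{CDN23}.

\subsection{Universality of Scholze's functor}
Our main result says that, over sufficiently ramified fields, the dual group imposes no restriction at all.

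\begin{theorem}[Corollary \ref{cor_irreducible}]\label{intro_irr}
Assume $e\geq q+2$. For every $m\geq1$ and every irreducible continuous representation $\rho\colon\Gal_F\to\GL_m(\bar\F_p)$, there is an irreducible admissible $\bar\F_p$-representation $\pi$ of $\GL_2(F)$ such that $\rho$ is a subquotient of $S^1(\pi)$.
\end{theorem}

This applies for instance to $\Q_p(\zeta_{p^2})$ for every $p\geq5$. Over such fields, one cannot attach parameters to all irreducible admissible mod $p$ representations in such a way that the analogue of Koshikawa's theorem holds. The theorem does not exclude a correspondence for a restricted class of representations, nor a categorical one as in \cite{EGH22}.

Irreducible mod $p$ Galois representations are tame, but the method also reaches wild ones. For a finite extension $E/F$, write
\[
\delta_{E/F}=v(\frakD_{E/F})+v(\varpi_E)-1
\]
for the logarithmic different, where $v(F^\times)=\Z$. It vanishes exactly when $E/F$ is tame.

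\begin{theorem}[Theorem \ref{thm_main}]
Let $\rho$ be a finite-dimensional $\bar\F_p$-representation of the Galois group of a finite Galois extension $E/F$. If $e\geq q(1+\delta_{E/F})+2$, then $\rho$ is a subquotient of $S^1(\pi)$ for some admissible representation $\pi$ of $\GL_2(F)$.
\end{theorem}

The inequality eventually holds along a totally ramified $\Z_p$-extension, however wild $\rho$ may be, see Corollary \ref{cor_tower}. We do not know the optimal bound on $e$, and we do not treat $p=2$ or $q=3$.

\subsection{Mumford curves and Hasse--Witt matrices}
Our representations are subquotients of spaces of functions on quotients of $\GL_2(F)$ by cocompact lattices, which we do not ask to be arithmetic. On such a space, $S^1$ computes the cohomology of the Drinfeld tower over a Mumford curve. We only need the first layer of this tower, whose geometry was described by Teitelbaum \cite{Tei90}.

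\begin{theorem}[Proposition \ref{prop_quotient}]
Let $B\in\varpi M_r(O/p)$. There are a Mumford curve uniformized by a cocompact Schottky group, a semistable model $\calY$ of a cyclic covering of it of degree $q+1$, and an $\F_q$-local system $\bbL$ on the dual graph, with the following property. The module $H^1(\calY,\calO/p\otimes\bbL)$ has a quotient on which the $q$-Frobenius has matrix
\[
\varpi^{1/(q+1)}\begin{pmatrix}0&B\\ B&0\end{pmatrix}.
\]
\end{theorem}

Let us indicate the ideas involved. Cocompactness of a Schottky group depends only on the dual graph and on the thickness of the nodes, so the smoothing parameters can be multiplied by arbitrary units. To first order, Frobenius is a kind of adjacency operator of the graph, weighted by these parameters. We impose a symmetry that cuts out two dimensions from each component. We then choose $\bbL$ so that the kernel of this operator is that of the Laplacian of a path with matrix conductances. This kernel consists of the constants, and the derivatives with respect to the units span all matrices. Successive approximation now produces any $B$, without knowledge of the higher order terms. Finally, we take for $B$ the Frobenius of an ideal of $O_E$. The idempotents of $E\otimes_F\bar F$ then give Artin--Schreier coverings which realize the regular representation of $\Gal(E/F)$.

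Several ingredients are classical. The first order calculation is a Frobenius analogue of Fay's formulae for degenerating periods \cite{Fay73}. The passage to characteristic $0$ is a form of the degeneration of Kummer theory to Artin--Schreier theory \cite{SOS89}, close to the theory of the canonical subgroup \cite{Kat73}. The computation of $S^1$ on a lattice quotient is Scholze's \cite{Sch18}.

\subsection{Notation}
The following notation for fields is used everywhere.
\begin{itemize}
\item $O$ is the ring of integers of $F$, $\varpi$ a uniformizer, $k=\F_q$ the residue field, and $R=O/p$, which is a $k$-algebra;
\item $\Cp$ is the completed algebraic closure of $F$, and $\F=\bar\F_p$ its residue field;
\item $v$ is the valuation with $v(\varpi)=1$, so that $v(p)=e$; the valuation of a vector is the minimum over its entries;
\item $F'/F$ is the unramified quadratic extension, with residue field $k'$;
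\item $w$ is a root of $w^{q+1}=\varpi$, and $L=F'(w)$;
\item roots of unity of order prime to $p$ are identified with their reductions, and $\mu^+,\mu^-\subset\mu_{q-1}$ are the sets of squares and of non-squares;
\item $A^{(q)}$ is the entrywise $q$-th power of a matrix or vector $A$.
\end{itemize}
For groups and spaces, we use the following.
\begin{itemize}
\item $G=\GL_2(F)$, and $G^0\subset G$ is the subgroup where the determinant is a unit;
\item $D$ is the quaternion division algebra over $F$, and $U_m=1+\frakm_D^m$;
\item $\Omega=\bbP^1\setminus\bbP^1(F)$ is the Drinfeld half-plane.
\end{itemize}
We regard $S^1(\pi)$ as a module over the Weil group $W_F$.

\section{Geometry of the first Drinfeld covering}

In this section, we glue a family of semistable curves by hand and compare its members with quotients of the Drinfeld tower.

\subsection{Chains of Drinfeld curves}\label{sec_chains}
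Let $\calC$ be the smooth projective plane curve over $W(k)$ with affine equation
\[
\xi^{q+1}=x-x^q .
\]
Its \emph{cusps} are the $q+1$ disjoint sections with $x\in\{0,\infty\}\cup\mu_{q-1}$. As local parameter we take $\xi$ at the finite cusps and $h=\xi/x$ at $\infty$. An element $\mu\in\mu_{q^2-1}$ acts on functions by $\xi\mapsto\mu\xi$ and $x\mapsto\mu^{q+1}x$, so that $h\mapsto\mu^{-q}h$.

Fix $n\geq1$ and take copies $P_1,\dots,P_n,Q_1,\dots,Q_n$ of $\calC$, which we call components. We identify their cusps in pairs. The resulting nodes are grouped into \emph{links}, as follows.
\begin{enumerate}
\item The link $\alpha_i^P$ joins $\infty\in P_i$ to $0\in Q_i$. The link $\alpha_i^Q$ joins $\infty\in Q_i$ to $0\in P_i$.
\item For $0<i<n$ there are two links of index $i$, one between $P_i$ and $Q_{i+1}$ and one between $Q_i$ and $P_{i+1}$. There is one link of index $0$ between $P_1$ and $Q_1$, and one of index $n$ between $P_n$ and $Q_n$. A link of index $i$ joins the cusp $\zeta$ to the cusp $\zeta$, for all $\zeta\in\mu^+$ if $i$ is even and for all $\zeta\in\mu^-$ if $i$ is odd.
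\end{enumerate}
Every cusp is used once. The dual graph is therefore connected, bipartite and $(q+1)$-regular.

Let $\Lambda=W(k)[[w_\alpha]]$, with one variable for each link $\alpha$. Formal patching \cite{HS99} gives a projective flat deformation $\calY/\Lambda$ of this nodal curve. It is the constant deformation away from the nodes. At a node with local parameters $s,s'$, it has the equation
\begin{equation}\label{eq_node}
ss'=w_\alpha\ \text{ in case (1)},\qquad ss'=\zeta w_\alpha\ \text{ at the cusp $\zeta$ in case (2)}.
\end{equation}
After extending scalars to $W(k')$, the gluing data have two kinds of symmetries.
\begin{itemize}
\item[(S1)] The group $\Delta=\mu_{(q^2-1)/2}$ acts on $\calY$ over $\Lambda$, where $\mu$ acts as $\mu$ on each $P_i$ and as $\mu^q$ on each $Q_i$. It preserves each link, because $\mu^{q+1}\in\mu^+$. Note that $\Delta$ contains $\mu_{q+1}$.
\item[(S2)] For $\mu\in\mu_{q+1}$, there is an automorphism that multiplies all the $w_\alpha$ by $\mu$, fixes the coordinates of each $P_i$, and acts as $\mu$ on each $Q_i$.
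\end{itemize}

Given units $\tau=(\tau_\alpha)$ of $O$, let $\calY_\tau/O_L$ be the base change along $w_\alpha\mapsto w\tau_\alpha$. Through (S2), the group $\Gal(L/F')=\mu_{q+1}$ acts semilinearly on $\calY_\tau$, commuting with (S1). Hence the generic fiber descends to a smooth curve $Y_\tau$ over $F'$, on which $\mu_{q+1}\subset\Delta$ acts freely.

\begin{lemma}\label{lem_mumford}
There is a cocompact Schottky group $\Gamma_\tau\subset\PGL_2(F)$ with $Y_\tau/\mu_{q+1}\simeq(\Gamma_\tau\backslash\Omega)_{F'}$. It is the fundamental group of the dual graph, and it lifts isomorphically to a subgroup of $G^0$.
\end{lemma}

\begin{proof}
The quotient $\calY_\tau/\mu_{q+1}$ is glued from projective lines by the $(q+1)$-th powers of the equations \eqref{eq_node}. Their right sides are uniformizers of $O$. So this quotient comes from a regular stable curve over $O$ with split, totally degenerate special fiber. By Mumford's theorem \cite{Mum72}, this curve is uniformized by a Schottky group $\Gamma_\tau$, and by regularity the universal cover of its dual graph is a subtree of the Bruhat--Tits tree. Being $(q+1)$-regular, this subtree is the whole tree. Thus $\Gamma_\tau$ is cocompact, with domain of discontinuity $\Omega$. As the graph is bipartite, each element of $\Gamma_\tau$ lifts to $G^0$. The group lifts because it is free.
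\end{proof}

We fix such a lift. A subgroup $\Gamma\subset\Gamma_\tau$ of finite index defines a covering of the dual graph, hence coverings $\calY_\Gamma\to\calY_\tau$ and $Y_\Gamma\to Y_\tau$. They inherit the action of $\mu_{q+1}$.

\subsection{Comparison with the Drinfeld tower}
Let $\calM_m$ be the quotient of the $m$-th Drinfeld covering \cite{Dri76} by the central element $\varpi\in G$. It is a rigid space over $F$ with commuting actions of $G$ and $D^\times$. We use the following facts. The first two are recalled in the introduction of \cite{CDN23}; for the third, see \cite{Dri74,SS91}.
\begin{itemize}
\item[(D1)] We have $\calM_0=\Omega\times_FF'$, with $G^0$ acting through $\Omega$. The map $\calM_m\to\calM_0$ is a torsor under $O_D^\times/U_m$.
\item[(D2)] The groups $G$ and $D^\times$ act on the geometric connected components of $\calM_m$ through the determinant and the reduced norm. Those of $\calM_1$ above a given one of $\calM_0$ form a torsor under $k^\times$.
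\item[(D3)] For $d$ prime to $p$, restriction to the annuli attached to the edges of the tree identifies $H^1_{\et}(\Omega_\Cp,\mu_d)$ equivariantly with the group of $\Z/d$-valued harmonic cochains.
\end{itemize}
Put $\Sigma_\Gamma=\Gamma\backslash\calM_1$. It is a $k'^\times$-torsor over $(\Gamma\backslash\Omega)_{F'}$.

\begin{proposition}\label{prop_drinfeld}
There is a subgroup of finite index in $\Gamma_\tau$ all of whose finite index subgroups $\Gamma$ have the following property. Let $\psi\colon\mu_{q+1}\to\F^\times$ be a faithful character. Then there are a character $\eta$ of $\Gal_{F'}$ of order dividing $q^2-1$ and a $\Gal_{F'}$-equivariant embedding
\[
H^1_{\et}(Y_{\Gamma,\Cp},\F)_\psi\otimes\eta\hookrightarrow H^1_{\et}(\Sigma_\Gamma\times_{F'}\Cp,\F)^- .
\]
Here the subscript denotes the $\psi$-eigenspace, and the superscript the part on which $-1\in D^\times$ acts by $-1$.
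\end{proposition}

\begin{proof}
By (D2), a geometric component of $\calM_1$ is a connected torsor over $\Omega_\Cp$ under $\mu_{q+1}\subset k'^\times$, and it is stable under $\SL_2(F)$. This group is transitive on the edges oriented from even to odd vertices. So the cochain attached to the component by (D3) is constant on these edges. By connectedness, its value generates $\Z/(q+1)$.

Now pull back $Y_\tau$ to $\Omega_\Cp$. Over each annulus, it is obtained by extracting the root $s$ of the coordinate $s^{q+1}$ on the side of the $P_i$, and $\mu\in\mu_{q+1}$ multiplies $s$ by $\mu$. Its cochain is thus constant with value $\pm1$. Hence, for a suitable embedding $\mu_{q+1}\hookrightarrow k'^\times$, the $k'^\times$-torsor induced from $Y_\tau$ becomes isomorphic to $\Sigma_{\Gamma_\tau}$ over $\Omega_\Cp$.

Over $\Gamma_\tau\backslash\Omega_\Cp$, the two torsors then differ by a homomorphism $\Gamma_\tau\to k'^\times$. If $\Gamma$ lies in its kernel, they differ over $(\Gamma\backslash\Omega)_{F'}$ by a homomorphism $\Gal_{F'}\to k'^\times$. We conclude by taking eigenspaces for an extension of $\psi$ to $k'^\times$, noting that $\psi(-1)=-1$.
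\end{proof}

\section{Coherent cohomology of the chains}

In this section, we compute Frobenius on the cohomology of $\calY$ to first order, and show that this suffices to prescribe a quotient of it. We work over $\bar\Lambda=\Lambda/p=k[[w_\alpha]]$, with maximal ideal $I$.

\subsection{Frobenius to first order}
Fix $r\geq1$. For each link, choose a matrix in $\GL_r(k)$, called the \emph{transport} from its $P$-side to its $Q$-side. The transport in the other direction is its inverse. These matrices glue the constant sheaves $k^r$ on the components to a local system $\bbL$, which is equivariant for (S1) and (S2). The $q$-th power map on $\calO$ induces a semilinear endomorphism $\varphi$ of
\[
\mathcal H=H^1(\calY_{\bar\Lambda},\calO\otimes_k\bbL).
\]
Consider a cusp $a$ of some component. A Laurent series $f$ in the local parameter at $a$ and a vector $y\in k^r$ define a class $[f]_a\otimes y\in\mathcal H$, by the Mayer--Vietoris sequence of the patching. Frobenius sends it to $[f^q]_a\otimes y$. These classes satisfy two relations.
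\begin{itemize}
\item[(R1)] If $f$ is a function on a component, regular away from the cusps, then $\sum_a[f]_a\otimes y=0$.
\item[(R2)] Suppose that $a$ is glued to $a'$ by $ss'=u$, with transport $t$. For a power series $f$ we have $[f(s)]_a\otimes y=-[f(u/s')]_{a'}\otimes ty$. In particular, this class lies in $I^2\mathcal H$ if $f$ vanishes to order at least $2$.
\end{itemize}
On each component, put
\[
u_0=[\xi^{-1}]_0,\qquad u_\pm=\sum_{\zeta\in\mu^\pm}[\xi^{-1}]_\zeta .
\]
Let $M\subset\mathcal H$ be the span of the classes $u_0\otimes y$ and $(u_+-u_-)\otimes y$ on all components, where $y$ runs through the standard basis of $k^r$.

\begin{lemma}\label{lem_basis}
The module $M$ is free on these classes, and it is a direct summand of $\mathcal H$ compatibly with $\varphi$. Modulo $I$, we have $u_0+u_++u_-=0$ on each component.
\end{lemma}

\begin{proof}
We may extend scalars to $k'$. Let $M'\subset\mathcal H$ be the sum of the eigenspaces of $\Delta$ for the characters $\mu^{-1}$ and $\mu^{-q}$. Since $\varphi$ raises characters to the $q$-th power, it preserves $M'$ and the sum of the other eigenspaces. On the closed fiber, $\mu_{q+1}$ acts trivially on $H^0$ and on the cohomology of the dual graph. Therefore $M'$ is free, and $M'/IM'$ is the corresponding part of the sum of the groups $H^1(\calC_k,\calO)\otimes k^r$ over all components.

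The differentials $x^a\xi^b\,d\xi$ with $a,b\geq0$ and $a+b\leq q-2$ form a basis of $H^0(\calC_k,\Omega^1)$. They have weights $(q+1)a+b+1$. Modulo $(q^2-1)/2$, the weight $q$ never occurs, and the weight $1$ occurs exactly for $d\xi$ and $x^{(q-1)/2}d\xi$. The residue pairings of $u_0$, $u_+$, $u_-$ with these two forms are
\[
(1,0),\qquad(-\tfrac12,-\tfrac12),\qquad(-\tfrac12,\tfrac12).
\]
Our classes lie in $M'$. By Serre duality and Nakayama's lemma, they form a basis of it and satisfy the stated relation.
\end{proof}

Let $V$ be the $k$-plane spanned by $u_0,u_+,u_-$ subject to this relation. Then $\bar M=M/IM$ is the sum of one copy of $V\otimes k^r$ for each component, and our basis identifies $M$ with $\bar M\otimes_k\bar\Lambda$. The two types of components give a grading $\bar M=\bar M_P\oplus\bar M_Q$. We call a map between spaces graded in this way \emph{even} if it preserves the two summands, and \emph{odd} if it exchanges them.

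Define linear forms $\lambda=(\lambda_\infty,\lambda_+,\lambda_-)$ on $V$ by
\begin{equation}\label{eq_lambda}
\lambda(u_0)=(1,1,1),\qquad\lambda(u_+-u_-)=(0,-\tfrac12,\tfrac12).
\end{equation}
They identify $V$ with the plane $\lambda_++\lambda_-=2\lambda_\infty$ in $k^3$. Put $\infty^*=0$ and $\pm^*=\pm$.

Each link $\alpha$ gives an odd endomorphism $T_\alpha$ of $\bar M$. Suppose that $\alpha$ meets a given component in $\infty$, in $\mu^+$ or in $\mu^-$, and let $a\in\{\infty,+,-\}$ accordingly. On the summand of that component, we set
\[
T_\alpha(u\otimes y)=\lambda_a(u)\,u_{a^*}\otimes ty .
\]
Here the right side lies on the component at the other end of $\alpha$, and $t$ is the transport towards it. On all other summands, $T_\alpha$ is zero. In particular, it vanishes on a component that $\alpha$ meets in the cusp $0$.

\begin{lemma}\label{lem_first_order}
The matrix $\Phi$ of $\varphi$ on $M$ is odd, and its entries only involve monomials of degree congruent to $1$ modulo $q+1$. Moreover,
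\[
\Phi\equiv\sum_\alpha w_\alpha T_\alpha\pmod{I^2}.
\]
\end{lemma}

\begin{proof}
The matrix is odd because $\varphi$ exchanges the two eigenspaces of $\Delta$. The symmetry (S2) commutes with $\varphi$, fixes the basis of $\bar M_P$, and multiplies that of $\bar M_Q$ by $\mu^{-1}$. As $\mu^{-q}=\mu$, we get $\Phi(\mu w_\alpha)=\mu\Phi(w_\alpha)$. This is the claim on degrees.

For $a\in k$, consider the function
\[
h_a=\frac{\xi}{x-a}=\xi^{-q}\bigl(1-(x-a)^{q-1}\bigr)
\]
on $\calC_k$. Up to terms vanishing to order at least $2$, it equals $\xi^{-q}$ at the cusp $a$, it equals $\xi/(b-a)$ at a finite cusp $b\neq a$, and it equals $h$ at $\infty$. Put
\[
o_\infty=[h]_\infty,\qquad o_\pm=\sum_{b\in\mu^\pm}b^{-1}[\xi]_b .
\]
We omit the vector $y$ and compute modulo $I^2\mathcal H$. Applying (R1) to $h_0$ gives
\[
\varphi(u_0)\equiv-o_\infty-o_+-o_- .
\]
Next, let $\chi$ be the quadratic character of $k^\times$, and apply (R1) to $\sum_{a\neq0}\chi(a)h_a$. The linear term of this function vanishes at $\infty$, as $\sum\chi(a)=0$. It vanishes at $0$, as $\sum\chi(a)/a=0$ for $q>3$. At $b\in k^\times$, its coefficient is $\chi(b)b^{-1}J$, where
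\[
J=\sum_{a\neq0}a^{(q-1)/2}(1-a)^{q-2}=\sum_{a\neq 0}\sum_{j=0}^{q-2}(j+1)a^{j+(q-1)/2}=-\tfrac12 .
\]
Therefore $\varphi(u_+-u_-)\equiv\frac12(o_+-o_-)$. For both basis vectors $u$ of $V$, we have shown that $\varphi(u)\equiv-\sum_a\lambda_a(u)o_a$. Finally, \eqref{eq_node} and (R2) give $o_a\otimes y=-w_\alpha u_{a^*}\otimes ty$, where $\alpha$ is the link through the cusps in question.
\end{proof}

\subsection{Choice of the local system}
Put $A_0=\sum_\alpha T_\alpha$, and let $\bar N=k^r\oplus k^r$ with its evident grading.

\begin{proposition}\label{prop_gadget}
For every $r$, one can choose $n$, $\bbL$ and an even map $\Theta_0\colon\bar M\to\bar N$ such that:
\begin{enumerate}
\item $\Theta_0A_0=0$;
\item $\Theta_0$ maps $\ker A_0$ bijectively onto $\bar N$;
\item the restrictions of the $\Theta_0T_\alpha$ span the space of odd maps $\ker A_0\to\bar N$.
\end{enumerate}
\end{proposition}

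\begin{proof}
Let $g_0,\dots,g_n\in\GL_r(k)$ be such that all $g_{i-1}+g_i$ are invertible. Then so are all $g_{i-1}^{-1}+g_i^{-1}$. We define $\bbL$ by the following transports:
\begin{itemize}
\item $g_i^{-1}$ from the $P$-side to the $Q$-side of each link of index $i$;
\item $2(g_{i-1}+g_i)^{-1}$ from $P_i$ to $Q_i$ along $\alpha_i^P$;
\item $2(g_{i-1}^{-1}+g_i^{-1})^{-1}$ from $Q_i$ to $P_i$ along $\alpha_i^Q$.
\end{itemize}
The situation is symmetric under exchanging $P$ with $Q$ and inverting all the $g_i$. On $P_i$ and $Q_i$, we write $\mathrm l,\mathrm r\in\{+,-\}$ for the signs used by the links of index $i-1$ and $i$.

We first compute the kernel. Let $m=(m_i)\in\bar M_P$. Since $u_0+u_++u_-=0$ is the only relation in $V$, we have $A_0m=0$ if and only if, for each $i$, the three vectors arriving at $Q_i$ have a common value $x_i\in k^r$. With the conventions $x_0=x_1$ and $x_{n+1}=x_n$, this means
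\[
\lambda_{\mathrm l}(m_i)=g_{i-1}x_{i-1},\qquad\lambda_{\mathrm r}(m_i)=g_ix_{i+1},\qquad2\lambda_\infty(m_i)=(g_{i-1}+g_i)x_i .
\]
Given the $x_i$, such an $m$ exists if and only if
\[
g_{i-1}(x_{i-1}-x_i)+g_i(x_{i+1}-x_i)=0\qquad(1\leq i\leq n),
\]
and it is then unique. As $x_0=x_1$, these equations say that all $x_i$ equal one vector $x$. Thus $\ker A_0\cap\bar M_P\simeq k^r$. By symmetry, $\ker A_0\cap\bar M_Q\simeq k^r$, where $x$ corresponds to the element with $\lambda_{\mathrm l}=g_{i-1}^{-1}x$ and $\lambda_{\mathrm r}=g_i^{-1}x$ on $Q_i$.

Define $\Theta_0$ on the summand of $Q_i$ by
\[
u_{\mathrm l}\otimes y\mapsto g_{i-1}y,\qquad u_{\mathrm r}\otimes y\mapsto g_iy,\qquad u_0\otimes y\mapsto-(g_{i-1}+g_i)y,
\]
and symmetrically on that of $P_i$. For $m\in\bar M_P$, we find
\[
\Theta_0A_0m=\sum_i(\lambda_{\mathrm l}+\lambda_{\mathrm r}-2\lambda_\infty)(m_i)=0 .
\]
Together with its mirror image, this proves (1). For $\alpha=\alpha_i^P$, the map $\Theta_0T_\alpha$ vanishes on $\bar M_Q$, and on $\ker A_0\cap\bar M_P$ it is $x\mapsto-(g_{i-1}+g_i)x$. Hence (3) holds as soon as the $g_{i-1}+g_i$ span $M_r(k)$ and the $g_{i-1}^{-1}+g_i^{-1}$ do as well.

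By \eqref{eq_lambda}, the element of $V\otimes k^r$ with $\lambda_\pm=y_\pm$ is
\[
u_0\otimes\tfrac12(y_++y_-)-(u_+-u_-)\otimes(y_+-y_-).
\]
So $\Theta_0$ acts on $\ker A_0\cap\bar M_Q$ by the matrix $\sum_{i=1}^n\theta(g_{i-1},g_i)$, where
\[
\theta(g,g')=-\tfrac12(g+g')(g^{-1}+g'^{-1})-(g-g')(g^{-1}-g'^{-1}).
\]
On $\ker A_0\cap\bar M_P$, it acts by $\sum_i\theta(g_{i-1}^{-1},g_i^{-1})$. Property (2) asks for both sums to be invertible.

It remains to choose the sequence. As $q\geq5$, there is some $c\in k\setminus\{0,-1,-2\}$. Let $\gamma_1,\dots,\gamma_{r^2}$ be the matrices $1+cE_{ab}$, with $E_{ab}$ the matrix units. Then $\gamma_j$ and $1+\gamma_j$ are invertible. Take for $(g_i)$ the string $1,\gamma_1,1,\gamma_2,\dots,1,\gamma_{r^2}$ repeated $p$ times, followed by $1,1$. The matrices $2$ and $1+\gamma_j$ span $M_r(k)$, and so do $2$ and $1+\gamma_j^{-1}$, which gives (3). In each of the two sums, the $p$ repetitions cancel, leaving $\theta(1,1)=-2$. This gives (2).
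\end{proof}

\subsection{Prescribed quotients}
A \emph{Frobenius module} over a $k$-algebra is a finite free module with an additive endomorphism $\varphi$ that is semilinear for the $q$-th power map. In coordinates, $\varphi(z)=\Phi z^{(q)}$ for a matrix $\Phi$.

Keep $n$ and $\bbL$ as in Proposition \ref{prop_gadget}. Let $M_\tau$ be the base change of $M$ to $O_L/p$ along $w_\alpha\mapsto w\tau_\alpha$. It is a direct summand of $H^1(\calY_\tau,\calO/p\otimes_k\bbL)$. For $B\in\varpi M_r(R)$, let $N_B$ be the Frobenius module $\bar N\otimes_kO_L/p$ with matrix $w\mathbf B$, where
\[
\mathbf B=\begin{pmatrix}0&B\\ B&0\end{pmatrix}.
\]
In coordinates, $\mu\in\mu_{q+1}\subset\Delta$ and $\sigma\in\Gal_{F'}$ act on $M_\tau$ by
\begin{equation}\label{eq_actions}
\mu(z_P,z_Q)=(\mu^{-1}z_P,\ \mu^{-q}z_Q),\qquad\sigma(z_P,z_Q)=\Bigl(\sigma z_P,\ \frac{w}{\sigma w}\,\sigma z_Q\Bigr).
\end{equation}
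We let them act on $N_B$ by the same formulae.

\begin{proposition}\label{prop_quotient}
For every $B\in\varpi M_r(R)$, there are units $\tau_\alpha\in1+\varpi O$ and an equivariant surjection of Frobenius modules $M_\tau\to N_B$ whose kernel has matrix $wU$ with $U$ invertible.
\end{proposition}

\begin{proof}
Write $\Phi_d$ for the part of degree $d$ of $\Phi$. By Lemma \ref{lem_first_order}, the matrix of $M_\tau$ is $wA(\tau)$, where
\[
A(\tau)=\sum_\alpha\tau_\alpha T_\alpha+\sum_{j\geq1}\varpi^j\,\Phi_{1+j(q+1)}(\tau)
\]
is an odd matrix over $R$. We look for $\tau$ and for an even lift $\Theta$ of $\Theta_0$ to $R$ such that
\begin{equation}\label{eq_intertwine}
\Theta A(\tau)=\mathbf B\,\Theta^{(q)} .
\end{equation}
This holds modulo $\varpi$ for $\tau=1$ and $\Theta=\Theta_0$, by property (1).

Suppose that it holds modulo $\varpi^j$, with $1\leq j<e$. Modulo $\varpi^{j+1}$, the difference of the two sides is $\varpi^jX$ for an odd map $X\colon\bar M\to\bar N$. Add $\varpi^jb_\alpha$ to $\tau_\alpha$ and $\varpi^j\Theta'$ to $\Theta$, where $b_\alpha\in k$ and $\Theta'$ is even. The right side does not change modulo $\varpi^{j+1}$, so $X$ is replaced by
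\[
X+\sum_\alpha b_\alpha\Theta_0T_\alpha+\Theta'A_0 .
\]
By property (3), we can choose the $b_\alpha$ so that the sum of the first two terms vanishes on $\ker A_0$. This sum then factors through $A_0$, and a suitable $\Theta'$ cancels it. By induction, \eqref{eq_intertwine} has a solution.

The map $\Theta\colon M_\tau\to N_B$ is a surjection of Frobenius modules. It commutes with \eqref{eq_actions}, being even and defined over $R$. Let the columns of $J$ be a basis of $\ker\Theta$ over $R$. By \eqref{eq_intertwine}, we have $A(\tau)J^{(q)}=JU$ for some $U$. The reduction of $U$ is the matrix of $A_0$ on $\ker\Theta_0$, which is invertible by property (2).
\end{proof}

\section{Artin--Schreier coverings}

We now pass from Frobenius modules to \'etale cohomology in characteristic $0$. Consider the fractional ideals
\[
\frakm=\{v>0\}\ \subset\ \fraka=\{v>-e/q\}\ \subset\ \fraka'=\{v>-e\}
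\]
of $\Cp$. Since $p\fraka'=\frakm$, raising to the $q$-th power defines an additive map $\fraka/\frakm\to\fraka'/\frakm$.

\begin{definition}
Let $N$ be a Frobenius module over $O_L/p$. We define $\Sol(N)$ as the kernel of
\[
\varphi-1\colon N\otimes_{O_L}\fraka/\frakm\longrightarrow N\otimes_{O_L}\fraka'/\frakm,
\]
where $\varphi(z\otimes a)=\varphi(z)\otimes a^q$. It is a $k$-vector space, functorial in $N$.
\end{definition}

\begin{lemma}\label{lem_AS}
Let $\mathcal Z$ be a projective semistable curve over $O_L$ with smooth, geometrically connected generic fiber $Z$. There is a natural $k$-linear injection
\[
\Sol\bigl(H^1(\mathcal Z,\calO/p)\bigr)\hookrightarrow H^1_{\et}(Z_\Cp,k).
\]
It commutes with all automorphisms of $\mathcal Z_{O_\Cp}$ lying over elements of $\Gal_F$.
\end{lemma}

\begin{proof}
Write $\wp(y)=y^q-y$. Let $\mathcal A$ be the ring of power-bounded functions on a smooth affinoid over $\Cp$. Then $\wp$ is additive on $\fraka\mathcal A$ modulo $\frakm\mathcal A$. For $y\in\fraka\mathcal A$, the polynomial $\wp(y+T)-\wp(y)$ is congruent to $T^q-T$ modulo $\frakm\mathcal A$. So Hensel's lemma gives:
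\begin{itemize}
\item[$(*)$] if $\wp(y)\equiv f$ modulo $\frakm\mathcal A$, there is a unique $y'\equiv y$ modulo $\frakm\mathcal A$ with $\wp(y')=f$.
\end{itemize}

Choose a finite affine open cover $(\mathcal U_i)$ of the $p$-adic completion of $\mathcal Z_{O_\Cp}$. The cohomology of $\calO$ is free, so it commutes with tensor products. Hence a class $z$ in the source is represented by functions $z_{ij}\in\fraka\calO(\mathcal U_{ij})$ forming a cocycle modulo $\frakm$. Moreover, there are $f_i\in\fraka'\calO(\mathcal U_i)$ with
\[
\wp(z_{ij})\equiv f_i-f_j\pmod\frakm .
\]
Over the generic fiber of $\mathcal U_i$, consider the finite covering $\wp(y_i)=f_i$. The function $y_i$ has supremum norm less than $|p|^{-1/q}$, so $qy_i^{q-1}-1$ is a unit and the covering is \'etale. By $(*)$, the translations by elements of $k$ make it a $k$-torsor, and the congruences $y_i\equiv y_j+z_{ij}$ glue these torsors to a $k$-torsor over $Z_\Cp$.

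Modulo $\frakm$, the $f_i$ are unique up to a common constant, and every constant in $\fraka'$ lies in $\wp(\fraka)$. Changing the cocycle by a coboundary translates the $y_i$. So the isomorphism class of the torsor depends only on $z$. The construction is natural, and it is $k$-linear because $\wp$ is so modulo $\frakm$.

If the torsor is trivial, a section gives functions $y_i$ on the generic fibers of the $\mathcal U_i$, of norm less than $|p|^{-1/q}$, with $y_i-y_j-z_{ij}$ of norm less than $1$. As the special fiber is reduced, we have $y_i\in\fraka\calO(\mathcal U_i)$ and $z_{ij}\equiv y_i-y_j$ modulo $\frakm\calO(\mathcal U_{ij})$. Thus $z=0$.
\end{proof}

\begin{lemma}\label{lem_lift}
In the situation of Proposition \ref{prop_quotient}, the map $\Sol(M_\tau)\to\Sol(N_B)$ is surjective.
\end{lemma}

\begin{proof}
Lift an element of $\Sol(N_B)$ to $z\in M_\tau\otimes\fraka/\frakm$. Then $z-\varphi(z)$ comes from the kernel of $M_\tau\to N_B$. As the matrix of $M_\tau$ is divisible by $w$, it is represented by a vector $d$ with $v(d)>v(w)-e$. Lift $U$ to an invertible matrix over $O$. The endomorphism $y\mapsto wUy^{(q)}-y$ of affine space over $\Cp$ is finite, hence surjective. Choose a preimage $y$ of $d$. Either $v(y)\geq-v(w)/(q-1)$, or the first term dominates and $v(w)+qv(y)=v(d)$. In both cases $v(y)>-e/q$, and $z+y$ is the desired lift.
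\end{proof}

\begin{lemma}\label{lem_regular}
Let $E/F$ be a Galois extension of degree $r$ with group $H$, and assume $e\geq q(1+\delta_{E/F})+2$. Then there are $B\in\varpi M_r(R)$, a character $\nu\colon\Gal_{F'}\to k'^\times$, and a $\Gal_{F'}$-equivariant injection
\[
k'[H]\otimes\nu\hookrightarrow\Sol(N_B).
\]
The action of $\mu\in\mu_{q+1}$ on the right induces multiplication by $\mu^{-1}$ on the left.
\end{lemma}

\begin{proof}
Let $\frakb\subset O_E$ be the largest ideal with $v(\frakb)\geq1/(q-1)$, and let $b_1,\dots,b_r$ be an $O$-basis of it. As $\frakb^q\subset\varpi\frakb$, we can write $b_j^q=\sum_iB_{ij}b_i$ with $B\in\varpi M_r(O)$. Let $(b_j^*)$ be the dual basis for the trace form. It lies in $(\frakb\frakD_{E/F})^{-1}$, and
\[
\beta:=v(\frakb\frakD_{E/F})<1+\delta_{E/F}+\frac1{q-1}.
\]
For $\gamma\in H$, put $y_\gamma=(\gamma b_j^*)_j$. This is the coordinate vector of the idempotent $\epsilon_\gamma=\sum_jb_j\otimes\gamma b_j^*$ of $E\otimes_F\Cp$ attached to $\gamma$. Expanding the identity $\epsilon_\gamma^q=\epsilon_\gamma$ shows that
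\begin{equation}\label{eq_idempotent}
v\bigl(y_\gamma-By_\gamma^{(q)}\bigr)\geq e-q\beta .
\end{equation}
Choose $c$ with $c^{q-1}=w^{-1}$, so that $v(c)=-1/(q^2-1)$. Then
\[
q\bigl(\beta-v(c)\bigr)<q(1+\delta_{E/F})+\frac q{q-1}+\frac q{q^2-1}<e .
\]
So $cy_\gamma$ has entries in $\fraka$, and \eqref{eq_idempotent} gives $wB(cy_\gamma)^{(q)}\equiv cy_\gamma$ modulo $\frakm$. We obtain a $k$-linear map
\[
k'[H]\to\Sol(N_B),\qquad\sum a_\gamma\gamma\mapsto\Bigl(c\sum a_\gamma y_\gamma,\ c\sum a_\gamma^qy_\gamma\Bigr).
\]
If an element maps to zero, then $c\sum a_\gamma\epsilon_\gamma\in\frakb\otimes\frakm$, where the $a_\gamma$ stand for their Teichm\"uller lifts. Projecting to the factor $\gamma$ of $E\otimes_F\Cp$ gives $ca_\gamma\in\frakm$, so $a_\gamma=0$. Thus the map is injective.

For $\sigma\in\Gal_{F'}$, put $\nu(\sigma)=\sigma(c)/c\in\mu_{q^2-1}$. Then $\nu(\sigma)^{q-1}=w/\sigma w$ and $\sigma y_\gamma=y_{\sigma\gamma}$. Both claims on the actions now follow from \eqref{eq_actions}.
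\end{proof}

\section{Proof of universality}

We are ready to return to Scholze's functor. Recall from \cite[Section 3]{Sch18} that $\pi\mapsto\calF_\pi$ is exact, and that the stalks of $\calF_\pi$ are isomorphic to $\pi$.

\begin{lemma}\label{lem_scholze}
Let $\Gamma\subset G^0$ be a lift of a cocompact Schottky group, and let $\pi_\Gamma$ be the space of locally constant $\F$-valued functions on $\Gamma\varpi^\Z\backslash G$. Then $\pi_\Gamma$ is admissible, and there is a $W_F$-equivariant injection
\[
\mathrm{Ind}_{\Gal_{F'}}^{\Gal_F}H^1_{\et}(\Sigma_\Gamma\times_{F'}\Cp,\F)^-\hookrightarrow S^1(\pi_\Gamma).
\]
\end{lemma}

\begin{proof}
Admissibility follows from the compactness of $\Gamma\varpi^\Z\backslash G$. We have
\begin{equation}\label{eq_scholze}
S^1(\pi_\Gamma)\simeq\varinjlim_mH^1_{\et}\bigl((\Gamma\backslash\calM_m)\times_F\Cp,\F\bigr).
\end{equation}
This is shown in the proof of \cite[Theorem 1.3]{Sch18}. We recall the argument, which does not use arithmeticity. At infinite level, the Drinfeld tower is isomorphic to the Lubin--Tate tower, by Faltings and Fargues, see \cite{SW13}. The latter is a $G$-torsor over $\bbP^1_\Cp$. We obtain a quasi-compact and quasi-separated map $f$ from $\varprojlim_m(\Gamma\backslash\calM_m)\times_F\Cp$ to $\bbP^1_\Cp$, whose geometric fibers are the profinite set $\Gamma\varpi^\Z\backslash G$. Hence $Rf_*\F=\calF_{\pi_\Gamma}$, and \eqref{eq_scholze} follows.

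By Hochschild--Serre, the kernel of the map from the term $m=1$ to the colimit is $H^1(U_1,\varinjlim_mH^0)$. The element $-1\in D^\times$ is central and has reduced norm $1$. By (D2), it acts trivially on this kernel. So the map is injective on the part where $-1$ acts by $-1$. Finally, the term $m=1$ is induced from $\Gal_{F'}$ by (D1).
\end{proof}

\begin{theorem}\label{thm_main}
Let $E/F$ be a finite Galois extension with $e\geq q(1+\delta_{E/F})+2$. Every finite-dimensional $\F$-representation $\rho$ of $\Gal(E/F)$ is a subquotient of $S^1(\pi)$ for some admissible $\F$-representation $\pi$ of $G$.
\end{theorem}

\begin{proof}
The maximal abelian extension of $F'$ of exponent $q^2-1$ is finite, tame and Galois over $F$. Adjoining it to $E$ does not change $\delta_{E/F}$, so we may assume that it is contained in $E$. Put $H=\Gal(E/F)$ and $H'=\Gal(E/F')$. As $\rho$ embeds in a finite sum of copies of $\F[H]$, it suffices to treat $\rho=\F[H]$.

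Take $r$ and $B$ as in Lemma \ref{lem_regular}, and $\tau$ as in Proposition \ref{prop_quotient}. Choose $\Gamma\subset\Gamma_\tau$ as in Proposition \ref{prop_drinfeld}, small enough that $\bbL$ becomes constant on $\calY_\Gamma$. Pullback gives a map of Frobenius modules
\[
M_\tau\to H^1(\calY_\Gamma,\calO/p)^{\oplus r},
\]
equivariant for $\Gal_{F'}\times\mu_{q+1}$. It is injective modulo the maximal ideal, as one sees by restricting to the components of the special fiber. So it is split injective as a map of modules. Lemmas \ref{lem_AS}, \ref{lem_lift} and \ref{lem_regular} now give equivariant maps
\[
k'[H]\otimes\nu\ \hookrightarrow\ \Sol(N_B)\ \twoheadleftarrow\ \Sol(M_\tau)\ \hookrightarrow\ H^1_{\et}(Y_{\Gamma,\Cp},k)^{\oplus r}.
\]
Extend scalars from $k$ to $\F$, and take the eigenspaces for the faithful character $\psi(\mu)=\mu^{-1}$ of $\mu_{q+1}$. The left term becomes $\F[H]\otimes\nu$. By Proposition \ref{prop_drinfeld}, the $\Gal_{F'}$-module $\F[H]\otimes\nu\eta$ is a subquotient of the sum of $r$ copies of $H^1_{\et}(\Sigma_\Gamma\times_{F'}\Cp,\F)^-$.

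The character $\nu\eta$ has order dividing $q^2-1$, so it factors through $H'$. Therefore $\F[H]\otimes\nu\eta$ is a nonzero free $\F[H']$-module. Inducing to $\Gal_F$ and applying Lemma \ref{lem_scholze}, we see that $\F[H]$ is a subquotient of $S^1(\pi_\Gamma^{\oplus r})$.
\end{proof}

\begin{corollary}\label{cor_irreducible}
If $e\geq q+2$, then every irreducible continuous $\F$-representation $\rho$ of $\Gal_F$ is a subquotient of $S^1(\pi)$ for some irreducible admissible $\F$-representation $\pi$ of $G$.
\end{corollary}

\begin{proof}
Wild inertia is a normal pro-$p$ subgroup, so it acts trivially on $\rho$. Theorem \ref{thm_main} thus applies with $\delta_{E/F}=0$, and $\rho$ is a subquotient of $S^1(\Pi)$ for some admissible $\Pi$.

The functor $S^1$ commutes with filtered colimits, as $\bbP^1_\Cp$ is quasi-compact and quasi-separated. An irreducible subquotient of a filtered colimit is a subquotient of one of its terms. By Zorn's lemma, there is a maximal subrepresentation $\Pi_0\subsetneq\Pi$ such that $\rho$ is not a subquotient of $S^1(\Pi_0)$.

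The quotient $\Pi/\Pi_0$ is admissible, because Iwasawa algebras of compact $p$-adic Lie groups are noetherian. It has an irreducible subrepresentation $\pi=\Pi_1/\Pi_0$. Indeed, choose a nonzero subrepresentation whose invariants under a fixed open pro-$p$ subgroup have minimal dimension, and take the subrepresentation that they generate. By maximality, $\rho$ is a subquotient of the middle term of the exact sequence
\[
S^1(\Pi_0)\to S^1(\Pi_1)\to S^1(\pi).
\]
Hence it is a subquotient of $S^1(\pi)$.
\end{proof}

\begin{corollary}\label{cor_tower}
Let $F_\infty=\bigcup_jF_j$ be a totally ramified $\Z_p$-extension of $F$, with no assumption on $e$. Let $\rho$ be any finite-dimensional continuous $\F$-representation of $\Gal_{F_\infty}$. For all large $j$, it extends to a representation of $\Gal_{F_j}$ which is a subquotient of $S^1(\pi)$ for some admissible representation $\pi$ of $\GL_2(F_j)$.
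\end{corollary}

\begin{proof}
For large $j$, the splitting field of $\rho$ descends to a compatible system of Galois extensions $E_j/F_j$ with the same group. By Tate \cite[Section 3.2]{Tat67}, we have $v(\frakD_{E_j/F_j})\to0$. If $e_j$ is the absolute ramification index of $F_j$, this means that $\delta_{E_j/F_j}/e_j\to0$. As $q$ is constant and $e_j\to\infty$, Theorem \ref{thm_main} applies to $E_j/F_j$ for all large $j$.
\end{proof}

\end{document}
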